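\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,text={160mm,240mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fb}{\mathfrak b}
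\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}

\title[Quillen's conjecture for normal algebras]{Quillen's Conjecture on the Cotangent Complex for Normal and Seminormal $\QQ$-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Quillen conjectured that if the Andr\'e--Quillen homology of a finite type map $R\to S$ of Noetherian rings vanishes in all large degrees, then it vanishes in all degrees $\geq3$. We prove this in characteristic zero when $S$ is normal, or seminormal with finite normalization. Nothing is assumed about the singularities of $R$ or the flat dimension of $S$. For arbitrary $S$ we show that the last nonvanishing degree, if it is at least three, is even and is attained at a prime of height at most one. The proof turns a hypothetical odd variable of a minimal model into a finite graded algebra over $k[t]$, and the trace of the regular representation then shows that the model was not minimal. The conjecture for arbitrary $S$ is not settled here.

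Keywords. Cotangent complex, Andr\'e--Quillen homology, minimal model, quasi-complete intersection, trace.

MSC(2020). Primary 13D03; Secondary 13D02, 14B25, 16E45.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $R\to S$ be a homomorphism of commutative Noetherian rings, essentially of finite type, with cotangent complex $L_{S/R}$. The Andr\'e--Quillen homology of an $S$-module $M$ is
\[
D_j(S/R;M)=H_j(L_{S/R}\otimes^{\mathbf L}_SM);
\]
see \cite{And,Qui}. These functors vanish for $j\geq1$ exactly when the map is smooth, and for $j\geq2$ exactly when it is a local complete intersection. Vanishing for $j\geq3$ defines the quasi-complete intersection maps \cite{AHS}. The quotient by an exact zero divisor is a basic example. Quillen predicted that the list ends here \cite[Conjecture 5.6]{Qui}.

\begin{conj}[Quillen]\label{conj:quillen}
If $D_j(S/R;-)=0$ for all $j\gg0$, then $D_j(S/R;-)=0$ for all $j\geq3$.
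\end{conj}

The case in which $S$ has finite flat dimension over $R$ was settled by Avramov \cite{Av99}, after the characteristic-zero work of Avramov and Halperin \cite{AH}. Briggs and Iyengar \cite{BI} strengthened that result. Without finite flat dimension, the conjecture is known when $R$ or $S$ is locally a complete intersection, and for algebra retracts \cite{AI}. Sch\"urg \cite{Sch} has recently proved it in positive characteristic, extending work of Turner in characteristic two. His proof uses homotopy operations that exist only in positive characteristic.

We work in characteristic zero. For a prime $\fq$ of $S$ with residue field $\kappa(\fq)$, put
\[
m(\fq)=\sup\{j: D_j(S/R;\kappa(\fq))\neq0\}.
\]
Our first result holds for every $S$.

\begin{theorem}\label{thm:intro-top}
Let $R\to S$ be a map of Noetherian $\QQ$-algebras, essentially of finite type, and let $\fq\in\Spec S$. If $3\leq m(\fq)<\infty$, then $m(\fq)$ is even, and $m(\fq')=m(\fq)$ for some prime $\fq'\subseteq\fq$ of height at most one.
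\end{theorem}

In particular, vanishing for all $j\geq4$ implies vanishing for $j=3$. The theorem also reduces the conjecture to targets of dimension at most one, which leads to the main result.

\begin{theorem}\label{thm:intro-main}
Let $R\to S$ be a map of Noetherian $\QQ$-algebras, essentially of finite type. Assume that $S_\fq$ is a complete intersection for every minimal prime $\fq$, and is a complete intersection or a Golod ring for every prime $\fq$ of height one. Then Conjecture~\ref{conj:quillen} holds for $R\to S$. In particular, it holds if $S$ is normal, or if $S$ is seminormal with finite normalization.
\end{theorem}

Thus a morphism from a normal complex variety to an arbitrary scheme of finite type over $\mathbb C$ has a perfect cotangent complex only if that complex has amplitude in $[0,2]$. The two theorems are proved in Section~\ref{sec:vanishing}.

One step resembles an argument of Zhang and Zuo \cite{ZZ}. To prove the Hassanzadeh--Nasrollah Nejad--Simis conjecture, they pass from a hypothetical counterexample to an algebra that is finite and free over $k[\varepsilon]/(\varepsilon^2)$. The trace of its regular representation then shows that $d\varepsilon\neq0$. We take a similar trace over a polynomial ring $k[t]$ with $t$ of positive degree. If the fibre over $t=1$ is a single point, the trace gives more: $dt$ is nonzero even modulo the irrelevant ideal, so $t$ is indecomposable.

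An odd variable at the top of a minimal model of $S$ has a decomposable boundary $z$, and we construct such an algebra in which $z$ becomes $t$. Most of the work goes into its two required properties, connectedness of the fibre and finiteness. The first was suggested by Mathew's uniqueness theorem for residue fields of rational $E_\infty$-rings \cite{Mat}, and it is phrased through Halperin's pure models \cite{Hal}. The second is a form of the mapping theorem of F\'elix and Halperin \cite{FH}, combined with the holonomy derivations of a fibration. We give direct proofs of both in the form needed.

These results do not settle Conjecture~\ref{conj:quillen} in full. They do not exclude an even value $m(\fq)\geq4$ at a minimal prime where $S$ is not a complete intersection. For reduced $S$, they reduce the conjecture to a conjecture of Avramov and Halperin on homotopy Lie algebras of one-dimensional rings; see Remark~\ref{rem:limits}.

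Section~\ref{sec:prelim} collects the background, and Section~\ref{sec:trace} contains the trace lemma. Sections~\ref{sec:fibres} and~\ref{sec:derivations} establish connectedness and finiteness. Section~\ref{sec:obstruction} combines them into an obstruction for minimal extensions, which Section~\ref{sec:vanishing} applies to the cotangent complex.

\section{Preliminaries and conventions}\label{sec:prelim}

Unless stated otherwise, all rings contain $\QQ$. A \emph{dg algebra} is graded-commutative and nonnegatively graded, with differential $\partial$ of degree $-1$. In Section~\ref{sec:fibres} we also use $\mathbb Z/2$-graded ones. We call $A$ \emph{bounded} if $H_i(A)=0$ for $i\gg0$, and then write $\sup A$ for the largest $i$ with $H_i(A)\neq0$. For a graded algebra $E$, the ideal of elements of positive degree is $E_+$.

\subsection{Andr\'e--Quillen homology}\label{subsec:aq}
We use localization, flat base change and the Jacobi--Zariski sequence as in \cite{And}. For maps essentially of finite type, vanishing of $D_j(S/R;-)$ for all $j\geq3$ can be tested on residue fields. So it is equivalent to $m(\fq)\leq2$ for all $\fq$.

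The ring $S_\fq$ is a quotient of a localization $R'$ of a polynomial ring over $R$, and $D_j(S_\fq/R';-)\cong D_j(S_\fq/R;-)$ for $j\geq2$. We may therefore study surjections of local rings.

A local ring $S$ with residue field $k$ is a complete intersection if and only if $D_j(k/S;k)=0$ for $j\geq3$. By Gulliksen's theorem \cite{Gul}, in characteristic zero it is enough that these groups vanish for $j\gg0$. The following consequence is well known.

\begin{lemma}\label{lem:ci}
If $m(\fq)<\infty$ and $S_\fq$ is a complete intersection, then $m(\fq)\leq2$.
\end{lemma}
\begin{proof}
Assume that $R\to S$ is a surjection of local rings with residue field $k$. The Jacobi--Zariski sequence of $R\to S\to k$ gives $D_j(S/R;k)\cong D_j(k/R;k)$ for $j\geq3$. By Gulliksen's theorem $R$ is a complete intersection, so these groups are zero.
\end{proof}

\subsection{Minimal models}
Let $(R,\fm,k)$ be Noetherian local. We write $R[X]$ for a dg algebra that is free on a graded set $X=\bigsqcup_{j\geq1}X_j$ with each $X_j$ finite. It is polynomial on the even variables and exterior on the odd ones. It is a \emph{minimal extension} of $R$ if $\partial X_1\subseteq\fm$ and the differential of $k\otimes_RR[X]$ maps $X$ into $(X)^2$.

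Every surjection $R\to S$ of local rings has a \emph{minimal model}, that is, a minimal extension with a quasi-isomorphism $R[X]\to S$ \cite[Section 7.2]{Av98}. For $j\geq2$, the classes of $\partial X_j$ minimally generate $H_{j-1}(R[X_{<j}])$. Let $L_j$ be the free $S$-module on $X_j$, and let
\[
c_j:L_j\longrightarrow L_{j-1}
\]
be induced by the part of $\partial$ that is linear in $X$. In characteristic zero this complex represents $L_{S/R}$ \cite[Section 9]{Qui}. The entries of the $c_j$ lie in the maximal ideal, so $\#X_j=\dim_kD_j(S/R;k)$.

If $x$ is an odd variable with $\partial x=z$, the sequence $0\to A\to A[x]\to xA\to0$ gives, up to a shift of the last term,
\begin{equation}\label{eq:odd}
0\longrightarrow H(A)/zH(A)\longrightarrow H(A[x])\longrightarrow\Ann_{H(A)}(z)\longrightarrow0.
\end{equation}

\begin{lemma}\label{lem:adjoin}
Let $A$ be a dg algebra with $H(A)\neq0$.
\begin{enumerate}
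\item If $y$ has even degree $j\geq2$ and $A[y]$ is bounded, then $A$ is bounded and $\sup A=\sup A[y]+j-1$.
\item If $x$ has odd degree $j\geq3$ and $A$ is bounded, then $\sup A[x]=\sup A+j$.
\item Let $B$ be a minimal extension of $R$, and let $z_1,\ldots,z_e\in B$ be cycles of even degree $n>0$. Suppose that $B^+=B[x_1,\ldots,x_e]$, with $\partial x_i=z_i$, is bounded. Then $H(B)$ is a finite module over $R[z_1,\ldots,z_e]$. If $H(B^+)$ is concentrated in degrees divisible by $n$, then so is $H(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The chain map $\partial/\partial y$ is surjective with kernel $A$. It gives exact sequences
\[
H_{i+1}(A[y])\to H_{i+1-j}(A[y])\to H_i(A)\to H_i(A[y]),
\]
and (1) follows. For (2), use \eqref{eq:odd} and note that $z$ annihilates the top homology of $A$.

For (3), put $B^{(i)}=B[x_1,\ldots,x_i]$. By \eqref{eq:odd}, the module $H(B^{(i-1)})/z_iH(B^{(i-1)})$ embeds in $H(B^{(i)})$. Since $z_i$ has positive degree, both assertions pass from $B^{(i)}$ to $B^{(i-1)}$ by the graded Nakayama lemma.
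\end{proof}

\subsection{The homotopy Lie algebra}
A local ring $S$ has a graded homotopy Lie algebra $\pi^*(S)$, and a surjection $R\to S$ induces a Lie homomorphism $\pi^*(S)\to\pi^*(R)$ \cite[Section 10]{Av98}. In characteristic zero this homomorphism is the $k$-dual of
\[
D_*(k/R;k)\longrightarrow D_*(k/S;k);
\]
see \cite{Qui,AH}. If $S$ is a Golod ring, then $\pi^{\geq2}(S)$ is a free graded Lie algebra \cite[Section 10.2]{Av98}. This is the only property of Golod rings used in the proof of the first assertion of Theorem~\ref{thm:intro-main}.

\section{Finite graded algebras and the trace}\label{sec:trace}

The following lemma is the graded counterpart of the finite-dimensional trace obstruction of \cite[Section 3]{ZZ}.

\begin{lemma}\label{lem:trace}
Let $k$ be an algebraically closed field of characteristic zero, and let $D=k[t]$ with $t$ of positive degree. Let $E$ be a commutative nonnegatively graded $D$-algebra that is free of finite rank $r>0$ over $D$. If $E/(t-1)E$ is a local ring, then
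\[
\tau=\tfrac1r\tr_{E/D}:E\longrightarrow D
\]
is a homomorphism of graded $D$-algebras. Consequently $t\notin E_+^2$.
\end{lemma}
\begin{proof}
Fix a homogeneous $D$-basis of $E$. If $b\in E$ is homogeneous, the diagonal entries of the matrix of multiplication by $b$ have the same degree as $b$. So $\tau$ preserves degrees. It is $D$-linear and $\tau(1)=1$.

The formation of the trace commutes with setting $t=1$. Each element of the $r$-dimensional local algebra $E/(t-1)E$ has the form $\alpha+\nu$ with $\alpha\in k$ and $\nu$ nilpotent, and its trace is $r\alpha$. Hence the reduction of $\tau$ at $t=1$ is the residue map, which is multiplicative.

For homogeneous $a,b\in E$, the element $\tau(ab)-\tau(a)\tau(b)$ of $D$ is therefore homogeneous and vanishes at $t=1$. So it is zero, and $\tau$ is multiplicative. Finally, $\tau(E_+^2)\subseteq t^2D$, while $\tau(t)=t$.
\end{proof}

\begin{remark}
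The rule $b\,dx\mapsto\tau(b)\,d\tau(x)$ defines a map $\Omega_{E/k}\to\Omega_{D/k}$. It fixes $dt$ and carries $E_+\Omega_{E/k}$ into $t\,\Omega_{D/k}$. So the conclusion can also be written as $dt\notin E_+\Omega_{E/k}$.
\end{remark}

\begin{example}[Both hypotheses are needed]
For $E=k[y]$ and $t=y^2$, the fibre over $t=1$ has two points, and $t\in E_+^2$. In characteristic $p$, the choice $t=y^p$ gives a local fibre, and again $t\in E_+^2$.
\end{example}

\section{The pure quotient and its fibres}\label{sec:fibres}

We now attach to a dg algebra an ordinary commutative ring, from which the algebra $E$ of Lemma~\ref{lem:trace} will be built.

\begin{definition}
Let $A$ be a dg algebra, graded by $\mathbb Z$ or by $\mathbb Z/2$, and let $N$ be the ideal generated by its odd elements. The \emph{pure quotient} of $A$ is
\[
\overline A=A/(N+\partial N).
\]
\end{definition}

The Leibniz rule shows that $N+\partial N$ is an ideal. It contains all boundaries, so there is a natural ring homomorphism $H(A)\to\overline A$.

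\begin{lemma}\label{lem:idempotent}
Let $A$ be a $\mathbb Z/2$-graded dg algebra in which $N$ is nilpotent.
\begin{enumerate}
\item If $\overline A=0$, then $H(A)=0$.
\item Every idempotent of $\overline A$ lies in the image of $H(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $1=\nu+\partial\nu'$ with $\nu,\nu'\in N$, then $\nu$ is a nilpotent cycle homologous to $1$. This proves (1).

For an even element $g$, the differential extends to $A[g^{-1}]$ by the quotient rule, and the pure quotient of $A[g^{-1}]$ is $\overline A[g^{-1}]$. Lift an idempotent $\bar g$ of $\overline A$ to an even element $g$. Since $g$ and $1-g$ generate the unit ideal, we have an exact sequence of complexes
\[
0\longrightarrow A\longrightarrow A[g^{-1}]\times A[(1-g)^{-1}]\longrightarrow A[(g-g^2)^{-1}]\longrightarrow0.
\]
The last term has zero pure quotient, so it is acyclic by (1). Hence
\[
H(A)\cong H(A[g^{-1}])\times H(A[(1-g)^{-1}]).
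\]
The class $(1,0)$ maps to $\bar g$ in $\overline A=\overline A[g^{-1}]\times\overline A[(1-g)^{-1}]$.
\end{proof}

The following notation is in force for the rest of this section and in Section~\ref{sec:derivations}.

\begin{setting}\label{setting}
The ring $(R,\fm,k)$ is complete Noetherian local, $k$ is algebraically closed, and $n\geq2$ is even. We are given a \emph{bounded} minimal extension $B^+=R[X_{\leq n+1}]$. Put $B=R[X_{\leq n}]$, write $X_{n+1}=\{x_1,\ldots,x_e\}$, and put $z_i=\partial x_i$. Finally, set
\[
F=k\otimes_RB,\qquad \cO=\overline F,\qquad \cH=H_{\mathrm{even}}(B).
\]
\end{setting}

The ring $\cO$ is a finitely generated graded $k$-algebra, and it is an $\cH$-algebra through $H(B)\to H(F)\to\cO$. By Lemma~\ref{lem:adjoin}(3), the ring $\cH$ is Noetherian and $H(B)$ is a finite $\cH$-module. Minimality gives
\begin{equation}\label{eq:decomposable}
z_i\in\cO_+^2\qquad(1\leq i\leq e).
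\end{equation}

\begin{prop}\label{prop:connected}
Let $\fn$ be a maximal ideal of $\cH$ containing $\fm\cH$. Then $\cO/\fn\cO$ is nonzero and has no idempotents other than $0$ and $1$.
\end{prop}
\begin{proof}
The Nullstellensatz gives $\cH/\fn=k$. Regard $B$ as $\mathbb Z/2$-graded. Choose even cycles $a_1,\ldots,a_r$ whose classes generate $\fn$, and include among them generators of $\fm$. For a tuple $s=(s_1,\ldots,s_r)$ of positive integers, put
\[
A_s=B[\epsilon_1,\ldots,\epsilon_r],\qquad \partial\epsilon_j=a_j^{s_j},
\]
with the $\epsilon_j$ odd. Write $A_{\mathbf 1}$ when all $s_j$ equal $1$. The substitution $\epsilon_j\mapsto a_j^{s_j-1}\epsilon_j$ is a map of dg algebras $A_s\to A_{\mathbf 1}$. On pure quotients it is the surjection
\[
\overline B/(a_1^{s_1},\ldots,a_r^{s_r})\longrightarrow\overline B/(a_1,\ldots,a_r)=\cO/\fn\cO,
\]
whose kernel is nilpotent. Each $A_s$ has finitely many odd variables, so Lemma~\ref{lem:idempotent} applies to it.

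\smallskip
\noindent\emph{Step 1: The fibre is nonempty.}
Adjoin the $\epsilon_j$ one at a time. By \eqref{eq:odd}, the homology remains a finite $\cH$-module at each stage. By Nakayama's lemma, its localization at $\fn$ remains nonzero. Hence $H(A_{\mathbf 1})\neq0$, and Lemma~\ref{lem:idempotent}(1) gives $\cO/\fn\cO\neq0$.

\smallskip
\noindent\emph{Step 2: For a suitable $s$, the image of $H(A_s)\to H(A_{\mathbf 1})$ lies in the image of $H(B)$.}
First let $A'$ be any dg $B$-algebra whose homology is finite over $\cH$, and let $a\in B$ be an even cycle. Compare the sequences \eqref{eq:odd} for $\partial\epsilon=a^q$ and for $\partial\epsilon=a$. The map between their last terms is
\[
a^{q-1}:\Ann_{H(A')}(a^q)\longrightarrow\Ann_{H(A')}(a).
\]
It is zero for large $q$, because the chain of annihilators stabilizes. For such $q$, the image of the map between the middle terms lies in the image of $H(A')$.

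Now use induction on $r$. Choose $s_1,\ldots,s_{r-1}$ so that the claim holds for $a_1,\ldots,a_{r-1}$. Then choose $s_r$ by the preceding paragraph, taking $a=a_r$ and $A'=B[\epsilon_1,\ldots,\epsilon_{r-1}]$ with these exponents. The map $A_s\to A_{\mathbf 1}$ factors through $A'[\epsilon_r]$ with $\partial\epsilon_r=a_r$. So its image in homology lies in the image of $H(A')$, and hence in the image of $H(B)$.

\smallskip
\noindent\emph{Step 3: The fibre is connected.}
An idempotent of $\cO/\fn\cO$ lifts to an idempotent of $\overline{A_s}$. By Lemma~\ref{lem:idempotent}(2), it then lifts to a class in $H(A_s)$. By Step~2 it lies in the image of $H(B)\to\cO/\fn\cO$, and this image is $\cH/\fn=k$.
\end{proof}

\section{Derivations of the pure quotient}\label{sec:derivations}

The ring $\cO$ need not be finite over $\cH$. We show that it is a polynomial ring over a subalgebra that is. The boundedness of $B^+$ enters through the next lemma, a special case of the mapping theorem \cite{FH}. Below, $k[u]$ has $u$ in degree two and zero differential.

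\begin{lemma}\label{lem:mapping}
Let $A=k[Z]$ be a bounded minimal extension of the field $k$. Then every map of dg $k$-algebras $\psi:A\to k[u]$ vanishes on $Z$.
\end{lemma}
\begin{proof}
We first construct an extension $A[\bar Z]$ with homology $k$. It has one variable $\bar w$ of degree $|w|+1$ for each $w\in Z$, and
\begin{equation}\label{eq:closure}
\partial\bar w=w+\eta_w,\qquad\eta_w\in(Z_{<|w|}).
\end{equation}
Suppose that $A'=k[Z_{<i}][\bar Z_{<i}]$ has been constructed, with $H(A')=k$, and let $w\in Z_i$. The cycle $\partial w$ lies in $(Z_{<i})^2$, and it equals $-\partial\eta$ for some $\eta\in A'$ of degree $i$.

We claim that $\eta\in(Z_{<i})$. Let $\eta_0$ be its component in $k[\bar Z_{<i}]$. Since $\partial$ maps $(Z_{<i})$ into $(Z_{<i})^2$, we have
\[
0\equiv\partial\eta\equiv\sum_{w'}(w'+\eta_{w'})\,\frac{\partial\eta_0}{\partial\bar w'}\pmod{(Z_{<i})^2}.
\]
If $\eta_0\neq0$, choose $w'$ of largest degree with $\partial\eta_0/\partial\bar w'\neq0$; such a $w'$ exists in characteristic zero. By \eqref{eq:closure}, the coefficient of $w'$ in the sum is exactly this derivative, a contradiction. So we may take $\eta_w=\eta$. The elements $w+\eta_w$ are cycles and freely generate $A'[Z_i]$ over $A'$. Adjoining the $\bar w$ therefore leaves the homology equal to $k$.

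Suppose now that $\psi(w)\neq0$, with $w\in Z$ of least possible degree. Regard $\Phi=k[u,u^{-1}]$ as a dg $A$-algebra through $\psi$. In $\Phi\otimes_AA[\bar Z]$, the boundary of $\bar w$ is the unit $\psi(w)$. Hence $\Phi\otimes^{\mathbf L}_Ak\simeq0$.

On the other hand, $H(A)$ is finite-dimensional. The truncations of the dg module $A$ therefore build it from finitely many shifts of $k$. It follows that $\Phi\simeq\Phi\otimes^{\mathbf L}_AA\simeq0$, which is false.
\end{proof}

Return to Setting~\ref{setting}. Write $R$ as a quotient of a regular local ring $P$, and let $P[W]\to R$ be a minimal model. Cycles lift along surjective quasi-isomorphisms. Adjoining the variables one at a time thus gives a surjective quasi-isomorphism $P[W][X_{\leq n+1}]\to B^+$ that is the identity on $X$. It restricts to a quasi-isomorphism $P[W][X_{\leq n}]\to B$. Tensoring with $k$ over $P$, put
\[
C=k[W][X_{\leq n}],\qquad C^+=k[W][X_{\leq n+1}].
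\]
These algebras have the following properties.
\begin{itemize}
\item $C^+$ is bounded, since $P$ is regular and $B^+$ is bounded.
\item $C/(W)=F$, and the map $H(B)\to H(F)$ factors through $H(C)$.
\item Both $k[W]$ and $C^+/(W)$ are minimal. So the linear part of the differential of $C^+$ vanishes on $W$ and consists of maps
\[
\ell_i:kX_i\longrightarrow kW_{i-1}.
\]
\end{itemize}
Here $kX_i$ and $kW_{i-1}$ denote the vector spaces spanned by these variables.

\begin{lemma}\label{lem:vertical}
Let $i\leq n$ be even and positive, and let $\lambda:kX_i\to k$ be a linear form vanishing on $\ker\ell_i$. Then $\cO$ has a $k$-derivation $\theta$ of degree $-i$ that annihilates the image of $\cH$ and restricts to $\lambda$ on $kX_i$.
\end{lemma}
\begin{proof}
Identify $F$ with the graded subalgebra $k[X_{\leq n}]$ of $C$. For $b\in F$, write
\[
\partial_Cb\equiv\partial_Fb+\sum_{w\in W}w\,\theta_w(b)\pmod{(W)^2},\qquad\theta_w(b)\in F.
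\]
Let $w$ have the odd degree $i-1$. The Leibniz rule shows that $\theta_w$ is a derivation of degree $-i$. Since $\partial W\subseteq(W)^2$, the coefficient of $w$ in $\partial_C^2b=0$ gives $\theta_w\partial_F=\partial_F\theta_w$. So $\theta_w$ induces a derivation of $\cO$.

If $b+\sum_ww\,b_w+\cdots$ is a cycle of $C$, the coefficient of $w$ in its boundary gives $\theta_w(b)=\partial_Fb_w$. Hence $\theta_w$ annihilates the image of $H(C)$ in $\cO$, and so the image of $\cH$.

Finally, write $\lambda=\mu\circ\ell_i$ for a linear form $\mu$ on $kW_{i-1}$, and take $\theta=\sum_{w\in W_{i-1}}\mu(w)\theta_w$.
\end{proof}

Call a $k$-algebra map $v:\cO\to k$ a \emph{nonzero point} if $v(\cO_+)\neq0$. Its \emph{order} is the least $i>0$ with $v(\cO_i)\neq0$. This number is even and at most $n$. The point $v$ vanishes on decomposable elements of degree $i$, and we call its restriction to $kX_i$ its \emph{leading form}.

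\begin{lemma}\label{lem:leading}
Let $v$ be a nonzero point of order $i$ with $v(z_1)=\cdots=v(z_e)=0$. Then its leading form vanishes on $\ker\ell_i$.
\end{lemma}
\begin{proof}
Send each even variable $y\in X_{\leq n}$ to $v(y)u^{|y|/2}$, and send $W$ and all odd variables to zero. Since $v(z_j)=0$ for all $j$, this defines a map of dg algebras $\phi:C^+\to k[u]$. It vanishes in degrees $1,\ldots,i-1$.

Like every free dg algebra over $k$ on variables of positive degree, $C^+$ is the tensor product of a minimal subalgebra $k[Z]$ and a contractible one. Moreover, $kZ$ maps isomorphically onto the homology of the linear part of $C^+$. This is the homologically graded form of \cite[Theorem 14.9]{FHT}.

For $y\in\ker\ell_i$, there is thus an element $y'\in kZ_i$ that differs from $y$ by an element of $kW_i$ and by decomposable terms. The map $\phi$ kills both differences, so $\phi(y)=\phi(y')$. The algebra $k[Z]$ is bounded, and Lemma~\ref{lem:mapping} gives $\phi(y')=0$.
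\end{proof}

\begin{prop}\label{prop:finite}
There is a graded subalgebra $\cO'\subseteq\cO$ containing the image of $\cH$ such that:
\begin{enumerate}
\item $\cO=\cO'[y_1,\ldots,y_r]$ is a polynomial ring on homogeneous elements of positive degree;
\item $\cO'$ is a finite module over $k[z_1,\ldots,z_e]$;
\item if $\ell_i$ is injective for every even $i\leq n$, then $\cO'_+$ is nilpotent.
\end{enumerate}
\end{prop}
\begin{proof}
Among the graded subalgebras that contain the image of $\cH$ and satisfy (1), choose one with $r$ maximal. This is possible because $r\leq\dim\cO$. Let $p:\cO\to\cO'$ be the retraction that kills the $y_j$. It shows that $\cO'$ is finitely generated.

We claim that $\cO'$ has no homogeneous derivation $\theta'$ that annihilates the image of $\cH$ and satisfies $\theta'(y)=1$ for a homogeneous $y$. Such a derivation has negative degree, so it is locally nilpotent. In characteristic zero the slice formula $b\mapsto\sum_j(-y)^j\theta'^j(b)/j!$ then gives $\cO'=(\ker\theta')[y]$. This contradicts the choice of $r$.

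Let $v':\cO'\to k$ be a $k$-algebra map with $v'(\cO'_+)\neq0$, and let $i$ be the order of $v=v'\circ p$. Suppose that the leading form of $v$ vanishes on $\ker\ell_i$, and take the corresponding derivation $\theta$ from Lemma~\ref{lem:vertical}. Both $\theta$ and $v$ vanish on decomposable elements of degree $i$, so they agree on $\cO_i$. Then $p\circ\theta|_{\cO'}$ is a derivation of the kind just excluded. Therefore the leading form of $v$ does \emph{not} vanish on $\ker\ell_i$.

By Lemma~\ref{lem:leading}, no such $v'$ annihilates all the $z_j$. The Nullstellensatz shows that $\cO'/(z_1,\ldots,z_e)$ is finite-dimensional, and (2) follows from the graded Nakayama lemma. Under the hypothesis of (3), no such $v'$ exists at all, so $\cO'_+$ is nilpotent.
\end{proof}

\section{The graded conormal obstruction}\label{sec:obstruction}

We can now apply the trace. The theorem below has no completeness or residue field hypothesis.

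\begin{theorem}\label{thm:obstruction}
Let $(R,\fm,k)$ be a Noetherian local $\QQ$-algebra and let $n\geq2$ be even. Let $R[X_{\leq n+1}]$ be a bounded minimal extension, and put $B=R[X_{\leq n}]$. Let $\fb\subseteq H(B)$ be the ideal generated by the homogeneous classes whose degree is not divisible by $n$. Then $H(B)/\fb$ vanishes in all large degrees.
\end{theorem}
\begin{proof}
There is a flat local map $R\to R'$ such that $R'$ is complete, $\fm R'$ is its maximal ideal, and its residue field is algebraically closed \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. The hypotheses and the conclusion are unaffected by this base change. So we may work in Setting~\ref{setting}.

Suppose that $H(B)/\fb$ is nonzero in infinitely many degrees. By Nakayama's lemma, the same is true of $H(B)/(\fb+\fm H(B))$. This is a commutative graded $k$-algebra, concentrated in degrees divisible by $n$ and finite over $k[z_1,\ldots,z_e]$. Some $z_j$ is therefore not nilpotent in it, and there is a $k$-point at which $z_j$ is nonzero. Homogenizing this point gives a map of graded $R$-algebras
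\[
\chi:\cH\longrightarrow D=k[t],\qquad|t|=n,\qquad\chi(z_j)=\alpha t,\quad\alpha\neq0.
\]
Let $\fn$ be the kernel of $\chi$ followed by evaluation at $t=1$. It is a maximal ideal containing $\fm\cH$.

Take $\cO'$ as in Proposition~\ref{prop:finite}, and let $E$ be the quotient of $\cO'\otimes_{\cH}D$ by its $t$-power torsion. By Proposition~\ref{prop:finite}(2), $E$ is a finite torsion-free graded $D$-module, so it is free. The torsion disappears at $t=1$, so
\[
E/(t-1)E=\cO'/\fn\cO'.
\]
The ring $\cO/\fn\cO$ is a polynomial ring over this finite-dimensional algebra. By Proposition~\ref{prop:connected}, the algebra is nonzero and has no nontrivial idempotents. Hence it is local, and Lemma~\ref{lem:trace} gives $t\notin E_+^2$.

However, applying the retraction $\cO\to\cO'$ to \eqref{eq:decomposable} gives $z_j\in(\cO'_+)^2$. The image of $z_j$ in $E$ is $\alpha t$, so $t\in E_+^2$. This is a contradiction.
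\end{proof}

\begin{example}
The ideal $\fb$ cannot be omitted. Take $R=k$ and $n=4$, with $|y|=2$, $|x|=5$, $\partial y=0$ and $\partial x=y^2$. Then $k[y,x]$ is bounded and minimal, while $B=k[y]$ is unbounded. Here $\fb=(y)$.
\end{example}

\section{Vanishing theorems}\label{sec:vanishing}

We first treat a surjection of local rings, with the notation $L_j$, $c_j$ of Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:local}
Let $R\to S$ be a surjection of Noetherian local $\QQ$-algebras with minimal model $R[X]$. Suppose that $X$ is finite and that the largest degree $m$ of a variable is at least three. Then:
\begin{enumerate}
\item $m$ is even;
\item the entries of $c_{m-1}$ are nilpotent in $S$;
\item either $D_m(S/R;\kappa(\fp))\neq0$ for every $\fp\in\Spec S$, or $c_m$ is a square matrix and
\[
D_m(S/R;\kappa(\fp))\neq0\quad\Longleftrightarrow\quad\det c_m\in\fp.
\]
\end{enumerate}
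\end{theorem}
\begin{proof}
(1) Suppose that $m$ is odd. Put $n=m-1$ and $B=R[X_{\leq n}]$. The homology of $R[X_{\leq n+1}]$ is $S$, in degree zero. By Lemma~\ref{lem:adjoin}(3), $H(B)$ is concentrated in degrees divisible by $n$, so $\fb=0$. Theorem~\ref{thm:obstruction} shows that $B$ is bounded. Lemma~\ref{lem:adjoin}(2) now gives
\[
0=\sup R[X]=\sup B+m\cdot\#X_m>0,
\]
a contradiction.

(2) Put $n=m-2$ and $B=R[X_{\leq n}]$. By Lemma~\ref{lem:adjoin}(1), the algebra $R[X_{\leq n+1}]$ is bounded. Suppose that an entry $\alpha$ of $c_{m-1}$ lies outside a prime $\fp$ of $S$. Say $\alpha$ is the coefficient of $y\in X_n$ in $z=\partial x$, where $x\in X_{n+1}$.

Let $|t|=n$. Define $\phi:B\to\kappa(\fp)[t]$ by the map $R\to S\to\kappa(\fp)$, by $\phi(y)=t$, and by sending all other variables to zero. The boundary of any variable of $B$ has degree less than $n$, and in degree zero it maps to zero in $S$. Hence $\phi\circ\partial=0$. The induced map on homology kills $\fb$ and sends $z^q$ to $\alpha^qt^q\neq0$ for every $q$. This contradicts Theorem~\ref{thm:obstruction}.

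(3) By (2), for every prime $\fp$ we have
\[
D_m(S/R;\kappa(\fp))=\ker(c_m\otimes\kappa(\fp)),\qquad
D_{m-1}(S/R;\kappa(\fp))=\coker(c_m\otimes\kappa(\fp)).
\]
Suppose that the kernel is zero for some $\fp$. Then $m(\fp)\leq m-1$. Since $m-1$ is odd and at least three, part (1) for the localized map gives $m(\fp)\neq m-1$. So the cokernel is zero as well, and $c_m$ is square. The last assertion follows from the first formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-top}]
By Section~\ref{subsec:aq}, we may assume that $R\to S$ is a surjection of local rings and that $\fq$ is the maximal ideal of $S$. Then $m=m(\fq)$ is the largest degree of a variable in the minimal model, and $m(\fp)\leq m$ for all $\fp$. By Theorem~\ref{thm:local}(1), $m$ is even.

In the first case of Theorem~\ref{thm:local}(3), take any minimal prime for $\fq'$. In the second case $\det c_m\in\fq$, and we take a prime minimal over $\det c_m$. Its height is at most one by Krull's principal ideal theorem.
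\end{proof}

This already proves the conjecture for normal $S$, by Lemma~\ref{lem:ci}. To go further, we examine the second case of Theorem~\ref{thm:local}(3).

\begin{prop}\label{prop:radical}
In the situation of Theorem~\ref{thm:local}, suppose that $D_m(S/R;\kappa(\fp))=0$ for some prime $\fp$. Then $\pi^*(S)$ has a finite-dimensional graded ideal containing a nonzero element of odd degree at least three.
\end{prop}
\begin{proof}
The kernel of $\pi^*(S)\to\pi^*(R)$ is a graded ideal. It is finite-dimensional by the Jacobi--Zariski sequence, because $X$ is finite. So it suffices to find an even $i\geq2$ for which
\begin{equation}\label{eq:not-onto}
D_{i+1}(k/R;k)\longrightarrow D_{i+1}(k/S;k)
\end{equation}
is not surjective.

By Theorem~\ref{thm:local}(3), $\#X_{m-1}=\#X_m=e>0$. This equality and the assertion about \eqref{eq:not-onto} are unaffected by the base change used in Theorem~\ref{thm:obstruction}. We may therefore work in Setting~\ref{setting}, with $n=m-2$.

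Lemma~\ref{lem:adjoin}(1) gives $\sup B^+=e(m-1)$. If $B$ were bounded, Lemma~\ref{lem:adjoin}(2) would give $\sup B=0$. But $H_n(B)\neq0$, since it is minimally generated by $z_1,\ldots,z_e$. So $B$ is unbounded.

By Nakayama's lemma and Lemma~\ref{lem:adjoin}(3), some $z_j$ is not nilpotent in $\cH/\fm\cH$. Choose a maximal ideal $\fn\supseteq\fm\cH$ with $z_j\notin\fn$. By Proposition~\ref{prop:connected}, $z_j$ is a unit in the nonzero ring $\cO/\fn\cO$. Hence $z_j$ is not nilpotent in $\cO'$. Proposition~\ref{prop:finite}(3) now gives an even $i\geq2$ with $\ker\ell_i\neq0$.

Extend the lifting of Section~\ref{sec:derivations} to a model $P[W][X]$ of $S$ over $P$. Its linear part over $k$ computes $D_*(S/P;k)$, and the subcomplex $kW$ computes $D_*(R/P;k)$. A nonzero element of $\ker\ell_i$ gives a class outside the image of $D_i(R/P;k)\to D_i(S/P;k)$. Since $P$ is regular and $i\geq2$, the Jacobi--Zariski sequences identify this map with \eqref{eq:not-onto}.
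\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro-main}]
Assume that $D_j(S/R;-)=0$ for $j\gg0$, and suppose that $m=m(\fq)\geq3$ for some $\fq$. By Theorem~\ref{thm:intro-top}, we may take $\fq$ of height at most one. By Lemma~\ref{lem:ci}, $S_\fq$ is not a complete intersection. So $\fq$ has height one and $S_\fq$ is Golod.

At a minimal prime $\fp\subset\fq$, Lemma~\ref{lem:ci} gives $D_m(S/R;\kappa(\fp))=0$. By Proposition~\ref{prop:radical}, the free Lie algebra $\pi^{\geq2}(S_\fq)$ has a nonzero finite-dimensional graded ideal. A nonzero element of top degree in this ideal is central, and so it lies in the graded centre of the enveloping algebra, which is a tensor algebra.

A tensor algebra on two or more generators has no graded-central elements of positive degree. So $\pi^{\geq2}(S_\fq)$ is free on one generator, and hence finite-dimensional. By Gulliksen's theorem $S_\fq$ is a complete intersection, a contradiction. This proves the first assertion.

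A normal ring is regular in codimension one. Suppose that $S$ is seminormal with finite normalization. Then $S$ is reduced, so its localizations at minimal primes are fields. Let $(A,\fm_A)$ be a nonregular localization of $S$ at a prime of height one, with normalization $\widetilde A$. The conductor is a radical ideal of $\widetilde A$ \cite{Tra}, so $\fm_A$ is the Jacobson radical of $\widetilde A$. Thus $\fm_A=a\widetilde A$ for a nonzerodivisor $a\in\fm_A$, and $\fm_A^2=a\fm_A$. So $A$ is Cohen--Macaulay of minimal multiplicity, and therefore Golod \cite[Section 5.2]{Av98}.
\end{proof}

\begin{corollary}
Conjecture~\ref{conj:quillen} holds for $\QQ$-algebras if $S$ is reduced and $S_\fq$ has embedding dimension at most three for every prime $\fq$ of height one.
\end{corollary}
\begin{proof}
These localizations have depth one. A local ring whose embedding dimension exceeds its depth by at most two is a complete intersection or Golod, by Scheja's theorem \cite[Section 5.3]{Av98}. Apply Theorem~\ref{thm:intro-main}.
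\end{proof}

\begin{remark}
The proof is local on $\Spec S$, and a local ring of residue characteristic zero contains $\QQ$. Sch\"urg's preprint \cite[Corollary 5.4]{Sch} shows that a perfect cotangent complex of a local homomorphism of positive residue characteristic has Tor-amplitude in $[0,2]$. Together with that result, Theorem~\ref{thm:intro-main} holds with no restriction on the characteristic.
\end{remark}

\begin{example}[The bound is sharp]
Let $R=k[a,b]/(ab)$ and $S=R/(a)=k[b]$. At the origin the minimal model is $R[x,y]$, with $\partial x=a$ and $\partial y=bx$. So $S$ is normal and $D_2(S/R;k)\neq0$.
\end{example}

\begin{remark}\label{rem:limits}
Two situations remain open. In the first, an even value $m(\fq)\geq4$ occurs at a minimal prime where $S$ is not a complete intersection. Our argument gives no obstruction to this.

In the second, such a value occurs at a prime $\fq$ of height one but at no minimal prime below it. Proposition~\ref{prop:radical} then produces a finite-dimensional ideal of $\pi^*(S_\fq)$ that is nonzero in an odd degree $\geq3$. Avramov and Halperin \cite{AH} conjectured that such ideals are concentrated in degrees one and two. Their conjecture for one-dimensional reduced local rings would therefore give Conjecture~\ref{conj:quillen} for all reduced $\QQ$-algebras $S$.
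\end{remark}

\end{document}
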